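\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{amsthm}
\usepackage{esint}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathbb V}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Confining thin elastic sheets without stress focusing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
\noindent
A thin elastic sheet that is forced into a small ball in $\R^3$ crumples, and
its energy is much larger than the square of its thickness $h$. We study the
same problem for an $n$-dimensional sheet in $\R^{n+k}$. For $k<n$ such a
sheet cannot be confined by a smooth isometric immersion. We prove that
nevertheless, for every $n$ and every $k\geq 2$, the Nash--Kuiper theorem for
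the flat metric holds in $C^1\cap W^{2,p}$ with some $p>2$. In particular the
energy of confinement is of order $h^2$, and the energy of minimizers does not
concentrate. Thus finite bending energy is an obstruction to confinement in
codimension one and in no other codimension.
\end{abstract}

\section{Introduction}
A crumpled sheet of paper is almost undeformed outside a network of ridges and
conical tips. This focusing of stress has been studied at length in physics,
see \cite{Witten} for a review. It is attributed to a geometric obstruction: a
smooth unstretched sheet contains long straight lines, so it does not fit into
a small container. As the thickness $h$ tends to zero, the sheet has to form
singularities, and these cost more than the energy $h^2$ of smooth bending.

Sharp lower bounds are known when the singularity is imposed by boundary
conditions. For a disc with the boundary values of a developable cone and a
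pinned center, Brandman, Kohn and Nguyen \cite{BKN} and M\"uller and Olbermann
\cite{MO} showed that the energy is $C_1h^2\ln(1/h)$ to leading order. Conti
and Dondl \cite{CD} have just obtained the logarithmic lower bound for a
clamped disc with a free center. For confinement, Conti and Maggi \cite{CM}
proved the upper bound $Ch^{5/3}$. The ratio of the energy to $h^2$ is known to
diverge, because $W^{2,2}$ isometric immersions into $\R^3$ are developable
\cite{Pakzad}.

\medskip

To isolate the cause of stress focusing, Kramer and Witten \cite{KW} considered
an $n$-dimensional sheet in a small ball of $\R^{n+k}$. If $k\geq n$ one can
roll up each coordinate direction separately, and the energy is of order $h^2$.
If $k<n$, Venkataramani, Witten, Kramer and Geroch \cite{VWKG} proved that no
smooth isometric immersion maps the unit ball into a ball of radius less than
$1/2$. For $k=1$ this remains true in $W^{2,2}$ by the developability theorem
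of Liu and Pakzad \cite{LP}. The range $2\leq k<n$ has remained open. In
\cite{KW} stretching and bending energy were expected to be comparable there,
while the simulations of three-dimensional sheets in $\R^5$ in \cite{DWVK}
showed point singularities and no ridges.

We determine the energy scaling in this range. The obstruction found in
\cite{VWKG} turns out not to affect it: two normal directions suffice to
confine a sheet of any dimension with no stretching and with finite bending
energy.

\section{Setting and statement of the main theorem}
Let $n,k\geq2$, and let $B_r(x)$ denote the open ball in $\R^n$, with
$B_r=B_r(0)$. An isometric immersion is a map $y$ with
$\nabla y^T\nabla y=Id$. As in the works cited above, self-intersections are
allowed. We will prove

\begin{theorem}\label{mainthm}
There is $p=p(n,k)>2$ with the following property. Let $f:\R^n\to\R^{n+k}$
have Lipschitz constant $L<1$ and let $r>0$. Then there is an isometric
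immersion $y\in C^1\cap W^{2,p}_{\rm loc}(\R^n,\R^{n+k})$ such that
\[
\sup_{\R^n}|y-f|\leq r,\qquad
\sup_{x_0\in\R^n}\fint_{B_r(x_0)}|\nabla^2y|^p\,\d x\leq \frac{C}{r^p},
\]
where $C$ only depends on $n$, $k$ and $L$.
\end{theorem}

The elastic energy and the class of confined deformations are
\begin{align*}
E_h(y)&=\int_{B_1}\left(|\nabla y^T\nabla y-Id|^2+h^2|\nabla^2y|^2\right)\d x,\\
V_R&=\left\{y\in W^{2,2}(B_1,\R^{n+k}):|y|\leq R\right\}.
\end{align*}
The direct method gives minimizers of $E_h$ in $V_R$.

\begin{corollary}\label{cor:energy}
There are $c,C,R_0>0$, depending only on $n$ and $k$, such that
\[
c\,\frac{h^2}{R^2}\leq\min_{y\in V_R}E_h(y)\leq C\,\frac{h^2}{R^2}
\qquad\text{for }0<h\leq R\leq R_0 .
\]
For fixed $R$ and $h\to0$, minimizers converge along a subsequence strongly in
$W^{2,2}$ to an isometric immersion $y$. Their stretching energy is $o(h^2)$,
and their energy densities, divided by $h^2$, converge in $L^1$ to
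$|\nabla^2y|^2$.
\end{corollary}

\begin{corollary}\label{cor:torus}
For every $n\geq2$ the flat torus $\R^n/\Z^n$ has an isometric immersion into
$\R^{n+2}$ of class $C^1\cap W^{2,p}$, for some $p>2$.
\end{corollary}

All three statements fail in codimension one by \cite{LP}. A smooth isometric
immersion of the torus needs $2n$ dimensions \cite{Tompkins}. The closest
rigidity result in higher codimension is due to Jerrard and Pakzad \cite{JP},
who proved that for $k<n$ isometric immersions of class $W^{2,p}$ are
developable if $p\geq\min\{2k,n\}$. On the flexible side, the theorem of Nash
and Kuiper \cite{Nash,Kuiper} has been extended to $C^{1,\alpha}$ for various
$\alpha<1$, see \cite{CDS,Inauen,LL} and the references there. These results
apply to general metrics, but they do not give square integrable second
derivatives, and the energy bounds that follow from them are of order $h^\beta$
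with $\beta<2$.

The proof iterates a construction which makes a short map exactly isometric on
most of its domain, and which halves an integral that measures the bending
energy still to be spent (Proposition \ref{prop}). The construction has three
steps. We start by replacing the map with a piecewise affine isometry that has
only finitely many local patterns (Lemma \ref{lem:origami}). Next we round the
folds at a scale $\e$ without any stretching. The defects left near faces of
codimension $j$ then have cost $\e^{j-2}$, which is small for $j\geq3$. The
last and decisive step concerns the conical singularities, $j=2$. With a second
normal direction a cone can be joined isometrically to an arbitrarily flat copy
of itself (Lemma \ref{lem:rings}).

Several ingredients are borrowed. Passing through an origami map is the
strategy of \cite{CM}, and we use the extension theorem and the coning
construction of Brehm \cite{Brehm}. The coordinates of Section \ref{sec:graphs}
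are a variant of Minty's correspondence between contractions and monotone maps
\cite{Minty}; planar origami maps are viewed as surfaces in an indefinite space
in \cite{CLR}. Lemma \ref{lem:rings} smooths the mirror reflections of shell
theory \cite{Pogorelov}. We also use Nash's spirals, and short maps that
degenerate in a controlled way at the boundary of an isometric region, as in
\cite{CS}.

From now on $c$ and $C$ are positive constants that depend only on $n$ and $k$,
unless we indicate otherwise.

\section{Graphs, frames and the inductive step}\label{sec:graphs}
Let $\V=\R^n\times\R^k\times\R^n$. We say that $z=(x,v,u)\in\V$ lies over $x$,
and we put
\[
\pi_+z=x+\tfrac u2,\qquad \pi_-z=\left(x-\tfrac u2,v\right),\qquad
Q(z)=|\pi_+z|^2-|\pi_-z|^2=2x\cdot u-|v|^2 .
\]
The bilinear form of $Q$ is written $\langle\cdot,\cdot\rangle$. A subset of
$\V$ is \emph{short} if $Q(z-z')\geq0$ for any two of its points, that is, if
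$\pi_-$ is a $1$-Lipschitz function of $\pi_+$ on it. It is \emph{null} if
$Q(z-z')=0$ for any two of its points. The affine hull of a null set is null
and has dimension at most $n$, and $Q(\cdot-q)$ is affine on it for every
$q\in\V$. Hence a short set remains short if we add the convex hull of a null
subset.

A \emph{graph} is a locally Lipschitz map $Y(x)=(x,v(x),u(x))$, which we
identify with its image. Its \emph{deficit} is the quadratic form
\[
D(\xi)=D_Y(\xi)=Q(\partial_\xi Y)=2\xi\cdot\partial_\xi u-|\partial_\xi v|^2 .
\]
We call $Y$ \emph{isometric} if $D=0$. In these coordinates the isometry
constraint thus takes exactly the form that it has in F\"oppl--von K\'arm\'an
theory. The deficit is a concave function of $\nabla Y$. For $\zeta$ with values
in $\R^k$ a direct computation gives
\begin{equation}\label{normal}
Y'=Y+(0,\zeta,\nabla v^T\zeta)\quad\Longrightarrow\quad
D_{Y'}(\xi)=D_Y(\xi)+2\zeta\cdot\partial_\xi^2v-|\partial_\xi\zeta|^2 .
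\end{equation}

\begin{lemma}\label{lem:basic}
Let $Y$ be an $L$-Lipschitz graph over a convex domain $K$ with
$D\geq\gamma\, Id$, $\gamma\geq0$.
\begin{enumerate}
\item[(i)] $Q(Y(x)-Y(x'))\geq\gamma|x-x'|^2$.
\item[(ii)] If $\gamma>0$, if $z,z'$ are within $\delta$ of the graph and if
$|z-z'|\geq C(L,\gamma)\delta$, then $Q(z-z')>0$.
\item[(iii)] Let $S$ be a short set that comes within $\delta$ of every point of
the graph. If $z\in S$ lies over $x$ and $B_{3\delta}(x)\subset K$, then
$|z-Y(x)|\leq C(L)\delta$. In particular, a short set that contains the graph
has no further points over the interior of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is Jensen's inequality, and (ii) follows from (i). For (iii) write
$z-Y(x)=(0,e_v,e_u)$. Take $\xi$ with $|\xi|=2\delta$ and
$\xi\cdot e_u=2\delta|e_u|$, and $z'\in S$ within $\delta$ of $Y(x+\xi)$. Then
\[
0\leq Q(z-z')\leq-|e_v|^2-2\delta|e_u|+C\delta|e_v|+C\delta^2 .\qedhere
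\]
\end{proof}

A \emph{frame} is an affine map $F=z_0+N_{P,W}\Delta_{A,a}$ of $\V$, where
\begin{align*}
\Delta_{A,a}(x,v,u)&=(Ax,\ av,\ a^2A^{-T}u),\\
N_{P,W}(x,v,u)&=\left(x,\ v+Px,\ u+P^Tv+(\tfrac12P^TP+W)x\right),
\end{align*}
$A$ is invertible, $a>0$, $P\in\R^{k\times n}$ and $W$ is skew. We call $a$ the
amplitude of $F$. Frames form a group. They multiply $Q(z-z')$ by $a^2$, map
graphs to graphs, and respect the operation \eqref{normal}, with $\zeta$
multiplied by $a$. To read $Y$ \emph{in the frame} $F$ means to consider the
graph $F^{-1}Y$, whose deficit is $a^{-2}D(A\,\cdot)$. We call $F$ and $F'$
\emph{equivalent} if $F^{-1}F'$ and its inverse are bounded by a constant.

Let $Y$ be a $C^2$ graph over an open set $U$ with $D>0$. Write $D_x$ for the
deficit at $x$ and $E(x,a)=\{x+\xi:D_x(\xi)<a^2\}$. Let $a(x)$ be the largest
$a>0$ such that $E(x,a)\subset U\cap B_1(x)$ and, on $E(x,a)$,
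\begin{equation}\label{gauge}
a|\partial_\xi^2v|\leq D_x(\xi),\qquad
a|\partial_\xi D(\eta)|\leq\tfrac12D_x(\xi)^{1/2}D_x(\eta)
\qquad\text{for all }\xi,\eta\in\R^n.
\end{equation}
Then $\frac12D_x\leq D\leq\frac32D_x$ on $E(x,a(x))$. Consequently $a(x)/4$ is
admissible at every $x'\in E(x,a(x)/2)$. If $a(x')>4a(x)$, the same argument
would apply with $x$ and $x'$ exchanged. Thus
\begin{equation}\label{slow}
\tfrac14a(x)\leq a(x')\leq4a(x)\qquad\text{for }x'\in E(x,a(x)/2).
\end{equation}
The \emph{cost density} of $Y$ is $m=|D|/a$, where $|D|$ is the largest
eigenvalue. It is the curvature of a corrugation of height $a$ and slope
$|D|^{1/2}$.

\begin{proposition}\label{prop}
There is $p=p(n,k)>2$ such that for every $Y$ as above there are a graph
$Y'\in C^2(U)$ and an open set $U'\subset U$ with the following properties.
\begin{enumerate}
\item[(i)] $D_{Y'}=0$ on $U\setminus U'$ and $0<D_{Y'}\leq\frac14D$ on $U'$.
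\item[(ii)] $|\nabla^l(Y'-Y)|\leq C(1+|\nabla v|+|D|^{1/2})\,a^{1-l}|D|^{l/2}$
on $U$, for $l=0,1,2$.
\item[(iii)] The cost density $m'$ of $Y'|_{U'}$ satisfies, for all $x_0\in\R^n$,
\[
\int_{U'}(m')^pe^{-|x-x_0|}\,\d x\leq\frac12\int_Um^pe^{-|x-x_0|}\,\d x .
\]
\end{enumerate}
\end{proposition}

We fix $U$ and $Y$ until this proposition is proved.

\section{Origami with finitely many local patterns}
All constants have to be independent of $Y$. We achieve this by making each
choice from a finite list. Given frames $F_i$, let $K_i(r)\subset\R^n$ be the
set which becomes $K(r)=[-r,r]^n$ in the frame $F_i$.

\begin{lemma}\label{lem:cover}
There are points $x_i\in U$ and frames $F_i$ such that:
\begin{enumerate}
\item[(a)] The sets $K_i(1)$ cover $U$. The sets $K_i(4)\subset E(x_i,a(x_i)/100)$
are locally finite in $U$, and each of them meets at most $C$ others.
\item[(b)] The amplitude of $F_i$ is comparable to $a(x_i)$. In the frame $F_i$
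we have $\|Y\|_{C^2(K(4))}\leq C$ and $D\geq c\,Id$ on $K(4)$.
\item[(c)] If $K_i(4)$ meets $K_j(4)$, then $F_i^{-1}F_j$ belongs to a finite
set that only depends on $n$ and $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the group of frames for which $A$ is lower triangular with
positive diagonal. For $x\in U$ define $F_x\in\mathcal G$ by $z_0=Y(x)$,
$a=a(x)$, $D_x(A\xi)=a^2|\xi|^2$, $P=\nabla v(x)$ and $W={\rm skew}\,\nabla u(x)$.
In this frame $E(x,a(x))=B_1$, $Y(0)=0$, $\nabla v(0)=0$ and
$\nabla u(0)=\frac12Id$. Second derivatives of $u$ are linear combinations of
first derivatives of ${\rm sym}\nabla u$, so \eqref{gauge} gives
$\|Y\|_{C^2(B_1)}\leq C$. By \eqref{slow}, $F_x^{-1}F_{x'}$ stays in a fixed
compact subset of $\mathcal G$ for $x'\in E(x,a(x)/2)$.

The group $\mathcal G$ is the semidirect product of its diagonal subgroup and a
unipotent algebraic group $\mathcal N$ defined over $\mathbb Q$. The integer
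points of such a group are cocompact \cite[Chapter II]{Rag}. Hence $F_x$ is
equivalent to a frame $\hat F_x=dg$, where $d\in\mathcal G$ is diagonal with
entries in $2^{\Z}$ and $g\in\mathcal N(\Z)$. If
$\hat F_x^{-1}\hat F_{x'}=g^{-1}d^{-1}d'g'$ lies in a given compact subset of
$\mathcal G$, then its diagonal part $d^{-1}d'$ takes finitely many values. Its
entries then have bounded denominators, so it takes finitely many values itself.

Fix a small number $\beta>0$ and compose $\hat F_x$ on the right with a map
$z\mapsto\beta z+(\beta j,0,0)$, $j\in\Z^n$, $|j|\leq C/\beta$. We can arrange
that in the new frame $x$ lies in $K(1/2)$ and $K(4)$ lies in $E(x,a(x)/100)$.
Finally take a maximal family $x_i$ for which the sets $E(x_i,ca(x_i))$ are
disjoint, with $c$ small. Then (a) follows from \eqref{slow} and a comparison of
volumes.
\end{proof}

\begin{lemma}\label{lem:origami}
There is a piecewise affine isometric graph $Z$ over $U$ whose restriction to
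$K_i(4)$, read in the frame $F_i$, belongs to a finite list that only depends on
$n$ and $k$. Null subsets of this restriction have diameter at most $1/10$.
\end{lemma}
\begin{proof}
An \emph{origami} is a short set which $\pi_+$ maps onto $\R^n$ and which is a
locally finite union of $n$-dimensional null polyhedra, its pieces. It is a
maximal short set, so it contains the convex hulls of its null subsets. Brehm's
theorem \cite{Brehm} states that a $1$-Lipschitz map from a finite subset of
$\R^n$ to $\R^{n+k}$ extends to a continuous piecewise affine isometry on $\R^n$.
Hence every short finite union of null simplices lies in an origami. An origami
need not be a graph. The \emph{index} of a piece is $n$ minus the dimension of
its projection to the $x$-space, and the piece is \emph{vertical} if its index
is positive.

{\bf 1.} Let $O$ be an origami, $q\notin O$ and $H=\{z\in O:Q(z-q)\leq0\}$. By
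the triangle inequality $\pi_+H$ is star-shaped about $\pi_+q$, so $H$ is
connected. Suppose that $H$ is bounded. \emph{Coning at $q$} removes the points
with $Q(z-q)<0$ and adds the segments $[q,z]$ with $z\in O$, $Q(z-q)=0$. The
result is short, since these segments are null. It is again an origami, since
$Q(\cdot-q)$ is affine on each piece and $\pi_+H$ is bounded.

For generic $q$, a piece of index $d$ gives rise to a new piece of index at most
$\max\{d-1,0\}$. Indeed, let $\Pi$ be the affine hull of the old piece. The new
one is spanned by $q$ and $\Pi'=\{z\in\Pi:Q(z-q)=0\}$. If $d\geq1$, then for
generic $q$ the function $Q(\cdot-q)$ is not constant on the fibres of the
projection of $\Pi$. So $\Pi'$ has the same projection as $\Pi$, and generically
$q$ does not lie over it. If $d=0$, the point $z\in\Pi$ with the same
$x$-component as $q$ has $Q(z-q)=-|v(z)-v(q)|^2$. Generically this is not zero,
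and then $q$ does not lie over the projection of $\Pi'$.

{\bf 2.} Consider a graph $Y$ over $K(4)$ with the bounds (b). Call an origami
$\delta$-\emph{dense} if it comes within $\delta$ of every point of this graph.
Let $O$ be $\delta$-dense, $\delta$ small. We claim that there is a
$C\delta$-dense origami $O'$ which is a graph over $K(2)$, and which agrees with
$O$ over all points at distance more than $C\delta$ from the projections of the
vertical pieces of $O$.

Suppose that all pieces with a point over $K(r)$, $r\leq3$, have index at most
$d$, where $d\geq1$. Let $A$ be the part of $K(r-C_2\delta)$ that lies below
vertical pieces, and let $\{x_l\}$ be a maximal $\delta$-separated subset of $A$.
We cone successively at generic points $q_l$ very close to
$Y(x_l)+(0,se_1,0)$, where $s=C_1\delta$ and $1\ll C_1\ll C_2$. By Lemma
\ref{lem:basic}(i) we have $Q(q_l-q_{l'})>0$ for $l\neq l'$, so $q_l$ is never
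removed once it has been added. By Lemma \ref{lem:basic}(ii), a point within
$\delta$ of the graph can only be removed by a $q_l$ at distance at most $Cs$.
Thus all intermediate origamis are $Cs$-dense, however many conings have been
made.

At each coning, Lemma \ref{lem:basic} now shows that the points of $H$ over
$K(7/2)$ are within $Cs$ of $q_l$. By density, so is the point of $H$ with the
same image under $\pi_+$ as $q_l$. Since $H$ is connected, all of $H$ is within
$Cs$ of $q_l$. So the coning is defined, and it takes place over $K(r)$. By
Lemma \ref{lem:basic}(iii), every $z\in O$ over $A$ satisfies
\[
Q(z-q_l)\leq-s^2+Cs\delta+C\delta^2<0
\]
for some $l$. In the end, therefore, all pieces with a point over
$K(r-C_2\delta)$ have index at most $d-1$.

After $n$ such rounds we obtain $O'$ without vertical pieces over $K(5/2)$. Two
points of $O'$ over the same $x$ form a null set, so the segment between them
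lies in $O'$. Hence over the interior of $K(5/2)$ the projection of $O'$ is
injective. It is open by invariance of domain and proper by Lemma
\ref{lem:basic}(iii). So it is a homeomorphism, and the claim follows.

{\bf 3.} Color the indices $i$ with $J\leq C$ colors so that sets $K_i(4)$ of
equal color are disjoint. Let $r_j=2-j/J$, and let $W_j(r)$ be the union of the
$K_i(r)$ of color at most $j$. We construct piecewise affine isometric graphs
$Z_j$ over $W_j(r_j)$ with $|Z_j-Y|\leq\delta_j=C^j\delta_0$ in the frames $F_i$.
Here $\delta_0$ is a small constant, and $Z_0$ is empty.

Let $i$ have color $j+1$ and work in the frame $F_i$. The graphs with the bounds
(b) have a finite $\delta_0$-net in $C^0$. In this step we replace $Y$ by a
nearest member of the net. Let $r'=(r_j+r_{j+1})/2$ and let $S$ be the part of
$Z_j$ over $W_j(r')\cap K_i(4)$. The set $S$ is short: two of its points at
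distance at most $C\delta_j$ lie over a common $K_{i'}(r_j)\subset W_j(r_j)$,
and for the others Lemma \ref{lem:basic}(ii) applies. Add to $S$ a maximal set
of points of $Y(K(4))$ that have distance at least $C\delta_j$ from $S$ and from
each other. The union is short, so it lies in a $C\delta_j$-dense origami $O$.

By Lemma \ref{lem:basic}(iii), $O$ equals $Z_j$ over the interior of
$W_j(r')\cap K_i(4)$, and it has no vertical pieces there. So the origami $O'$
of Step 2 equals $Z_j$ over $W_j(r_{j+1})\cap K_i(2)$. We let $Z_{j+1}$ be $O'$
over $K_i(r_{j+1})$ and $Z_j$ over $W_j(r_{j+1})$.

This step only uses the member of the net, the restriction of $Z_j$ to $K_i(4)$,
and the colors and relative frames of the neighbors of $i$. By (c) and induction
these data take finitely many values. We fix the choices once for each value.
Then $Z=Z_J$ has the finiteness property. The last assertion follows from Lemma
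\ref{lem:basic}(ii).
\end{proof}

\begin{lemma}\label{lem:faces}
The affine pieces of $Z$ can be merged into convex polytopes, the \emph{cells},
which meet face to face and have the following property. For each face $\sigma$
of codimension $j\geq0$ there is a frame $F_\sigma$, with coordinates
$x=(x',x'')\in\R^j\times\R^{n-j}$, in which $\sigma$ lies over $\{x'=0\}$ and the
tangent cone of $Z$ along $\sigma$ is
\[
Z_\sigma(x)=\big(x,\ v_\sigma(x'),\ (u_\sigma(x'),0)\big).
\]
For $j\geq1$ there are $b>0$ and a unit vector $\nu_\sigma\neq\pm e_k$ in $\R^k$
with
\begin{equation}\label{pointed}
\nu_\sigma\cdot v_\sigma(x')\geq8b|x'| .
\end{equation}
\end{lemma}
\begin{proof}
We argue near a point over $K_i(1)$ and consider only the part of $Z$ over
$K_i(4)$. By Lemma \ref{lem:basic} it is short and contains the convex hulls of
those null subsets which lie over the interior. Define a cell as the
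intersection of $Z$ with the affine hull of one of its pieces. This is a convex
polytope of diameter at most $1/10$, and it does not depend on $i$.

A point $z\in Z$ belongs to a cell $\sigma_0$ if and only if $Q(z-z')=0$ for all
$z'\in\sigma_0$, since null sets have dimension at most $n$. The functions
$Q(\cdot-z')$ are nonnegative and affine on every cell and on every segment in
$Z$. This has two consequences. Two cells intersect in a face of each. And a
segment in $Z$ with an interior point in a face $\sigma$ lies in every cell that
contains $\sigma$, and therefore in $\sigma$.

Choose $F_\sigma$ so that $\sigma$ lies over $\{x'=0\}$ and $Z=(x,0,0)$ on an
adjacent cell. The components $v$ and $u=(u',u'')$ of the tangent cone depend
only on $x'$, and the mixed part of $D=0$ gives $u''=0$. Suppose that $0$ is a
convex combination, with weights $\lambda_l>0$, of points
$(x_l',v_\sigma(x_l'))$ with $|x_l'|=1$. Put $z_l=Z_\sigma(x_l',0)$. Then
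\[
0=Q\Big(\sum_l\lambda_lz_l\Big)
=-\frac12\sum_{l,l'}\lambda_l\lambda_{l'}Q(z_l-z_{l'}),
\]
so $\{z_l\}$ is null and its convex hull lies in $Z_\sigma$. It follows that
$\sum\lambda_lz_l=0$ and that $Z_\sigma$ contains the line $\R z_1$. This
contradicts the statement on segments.

By separation there are a unit vector $\nu$ and a vector $\beta$ with
$\nu\cdot v_\sigma(x')+\beta\cdot x'>0$ for $|x'|=1$. The condition is open, so
we may take $\nu\neq\pm e_k$. A frame $N_{P,0}$ removes $\beta$.
\end{proof}

We identify faces with their projections to $U$, and we call faces of
codimension one \emph{folds}. For each $\sigma$ pick $i$ such that $\sigma$ meets
$K_i(1)$. We choose $F_i^{-1}F_\sigma$ and $\nu_\sigma$ once for each face of
each member of the list. Then the faces near $\sigma$, with their frames and the
graph $Z$, form one of finitely many configurations in the frame $F_\sigma$.
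\emph{Constants determined by these configurations therefore only depend on $n$
and $k$.} In particular we fix $b\leq1/4$ and $c_0\leq1/4$ such that
\eqref{pointed} holds and $|v_\sigma(x')|\leq b/4$ for $|x'|\leq c_0$, for all
faces of positive codimension.

\section{Rounding of folds and flattening of cones}
In this section we work in the cross-section of a face, that is, we drop the
variables $x''$ and $u''$.

A \emph{parallel normal} of a smooth isometric graph is a field $\eta$ with
$Q(\eta)=-1$ which is $Q$-orthogonal to the tangent spaces and whose derivatives
are tangent. It is the sum of a tangent vector and
$(0,\hat\nu,\nabla v^T\hat\nu)$, where $\hat\nu$ is a unit vector that we call
its \emph{direction}. A frame maps a parallel normal to a constant multiple of a
parallel normal with the same direction. Fix an arc $\Upsilon\subset S^{k-1}$
from $e_k$ to a nearby point $e\neq e_k$ which contains none of the finitely
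many vectors $\pm\nu_\sigma$.

\begin{lemma}\label{lem:fold}
For each fold $\sigma$ there is a smooth isometric graph over $\R$ which equals
$Z_\sigma$ for $|x'|\geq1$. It has a parallel normal with direction in $\Upsilon$
which equals $(0,e_k,\nabla v^Te_k)$ for $|x'|\geq1$.
\end{lemma}
\begin{proof}
Write $s=x'$, and let $P_-\neq P_+$ be the two slopes of $v_\sigma$. We look for
a graph $M$ with $M'=(1,P,|P|^2/2)$, where $P=P_\pm$ for $\pm s\geq1$ and
\begin{equation}\label{moments}
\int_{-1}^1(P,|P|^2)\,\d s=(P_-,|P_-|^2)+(P_+,|P_+|^2).
\end{equation}
The field $\eta=\mu M'+(0,\hat\nu,P\cdot\hat\nu)$ satisfies $\eta'=\mu'M'$
provided that
\[
\hat\nu\cdot P'=0,\qquad \hat\nu'=-\mu P' .
\]
With $\mu=0$ we can move $P$ in any direction orthogonal to $\hat\nu$. With
$\mu=-1$ we can move $\hat\nu$ along $\Upsilon$, keeping $P-\hat\nu$ fixed. While
$P$ rests we can change $\mu$. Since $e^\perp+e_k^\perp=\R^k$, these moves join
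any two values of $P$ smoothly, starting and ending with $\hat\nu=e_k$ and
$\mu=0$.

Half of the right hand side of \eqref{moments} lies strictly above the paraboloid
$\{(P,|P|^2)\}$. So it is an interior point of the convex hull of finitely many
points $(P_l,|P_l|^2)$. Let $P$ travel from $P_-$ to $P_+$ through all the $P_l$.
If the time spent in motion is small enough, the resting times at the $P_l$ can
be chosen so that \eqref{moments} holds.
\end{proof}

We fix one rounding for each of the finitely many cones $Z_\sigma$ of folds. Now
let $\sigma$ have codimension two, and round the adjacent folds, each in its own
frame. Outside a disc in the cross-section of $\sigma$ this gives a smooth
isometric graph, the \emph{rounded cone}. It is affine on finitely many sectors
and a cylinder over each of the strips between them. It is Lipschitz and has
bounded distance from $Z_\sigma$. The parallel normals of the folds, with their
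$x''$-components dropped, fit together to a bounded parallel normal $\eta$ with
direction in $\Upsilon$.

The next lemma is the reason why codimension two differs from codimension one.
Let $S_t(x,v,u)=(x/t,v,tu)$. This map preserves $Q$ and multiplies the slope of
$v$ by $t$.

\begin{lemma}\label{lem:rings}
There is a sequence of values $t\to0$, the same for all $\sigma$, with the
following property. Let $M$ be a smooth graph over $\R^2$ which equals the
rounded cone for $|x|\geq r$. Then there is a smooth graph $M_t$ over $\R^2$
which equals $M$ outside a compact set, contains a translate of $S_tM(B_r)$, and
is isometric outside this translate.
\end{lemma}
\begin{proof}
Let $\nu=\nu_\sigma$ and $\omega_0=(0,\nu,0)$. For $Q(\omega)=-1$ let
$J_\omega z=z+2\langle z,\omega\rangle\omega$ be the reflection in $\omega^\perp$.
It preserves $Q$.

{\bf 1.} For $\tau<1$ close to $1$, the map $S_\tau$ is a product of $16$
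reflections $J_\omega$ with $\omega$ as close to $\omega_0$ as we like. To see
this fix $l\in\{1,2\}$ and consider the matrix
\[
\Xi=\begin{pmatrix}\sqrt2\,x_l&\nu\cdot v\\ \nu\cdot v&\sqrt2\,u_l\end{pmatrix}.
\]
For $\omega=(0,\nu,se_l/\sqrt2)$ the map $J_\omega J_{\omega_0}$ acts by
$\Xi\mapsto L_s\Xi L_s^T$, where
$L_s=\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$, and it fixes the
remaining coordinates. For $\omega=(se_l/\sqrt2,\nu,0)$ the same holds with
$L_s^T$ in place of $L_s$. With $d=1+s^2$ we have
\[
L_{-s/d}\,L_s^T\,L_s\,L_{-s/d}^T={\rm diag}(d,1/d).
\]
This product multiplies $x_l$ by $d^2$ and $u_l$ by $d^{-2}$. Using both values
of $l$ we obtain $S_\tau$ with $\tau=d^{-2}$.

{\bf 2.} We show how to pass isometrically from $M$ to a mirror image of $M$.
Outside a large disc choose a smooth unit vector field $X$ which is close to
$x/|x|$ and which, on each strip, is parallel to that strip. Then
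$\nabla^2M(X,\cdot)=0$, so the tangent field $T=\partial_XM$ has tangent
derivatives. By \eqref{pointed} we have $\langle T,\omega\rangle\leq-c$ for
$\omega$ close to $\omega_0$. Hence
\[
\eta_\omega=\eta-\frac{\langle\eta,\omega\rangle}{\langle T,\omega\rangle}\,T
\]
is a bounded parallel normal that is orthogonal to $\omega$. The function
$\varphi=\langle M,\omega\rangle$ tends to $-\infty$ as $|x|\to\infty$.

Let $I$ be a short interval of very negative numbers, so that $\{\varphi\in I\}$
is a ring far from the origin. Choose a smooth function $\theta$ which is $0$ to
the left of $I$ and $\pi$ to the right of $I$, with $\int_I\sin\theta=0$. Let
$f'=1-\cos\theta$ and $g'=\sin\theta$, with $f=g=0$ to the left of $I$, and put
\[
\tilde M=M+f(\varphi)\,\omega+g(\varphi)\,\eta_\omega .
\]
Outside the ring $\tilde M=M$, and inside it $\tilde M$ is a translate of
$J_\omega M$. On the ring
\[
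\d\tilde M=(\d M+g\,\d\eta_\omega)+(f'\omega+g'\eta_\omega)\,\d\varphi .
\]
The first bracket is tangent to $M$. So it is null and orthogonal to
$\eta_\omega$. Its product with $\omega$ is $\d\varphi$. Therefore
\[
Q(\d\tilde M)=\big(2f'-(f')^2-(g')^2\big)\,\d\varphi^2=0 .
\]

We also need the Jacobian of the $x$-component of $\tilde M$. Once the position
of the ring is fixed, $g\,\d\eta_\omega$ is as small as we like for $I$ short.
Without this term, and for $\omega=\omega_0$, the Jacobian is
$1+\sin\theta\,\partial_\xi\varphi$, where $\xi$ is the $x$-component of
$\eta_{\omega_0}$. Since
$\eta_{\omega_0}=\partial_\xi M+(0,\hat\nu,\nabla v^T\hat\nu)$ is orthogonal to
$\omega_0$, we have $\partial_\xi\varphi=\hat\nu\cdot\nu$. Thus the Jacobian is at
least
\begin{equation}\label{jac}
1-\max_{\hat\nu\in\Upsilon}|\hat\nu\cdot\nu|>0 .
\end{equation}
The fields $\nabla M$, $T$ and $\eta$ are bounded, and $J_{\omega_0}$ does not
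change $x$. So the Jacobian remains positive if $\omega$ is close to $\omega_0$
and if $\tilde M$ is composed with a linear map close to $Id$ or to
$J_{\omega_0}$. The required closeness does not depend on the position of the
ring.

{\bf 3.} Fix $\tau$ close enough to $1$ and let $t=\tau^N$. Repeating the word of
Step 1 we write $S_t=J_{\omega_1}\cdots J_{\omega_{16N}}$. Choose disjoint nested
rings around $B_r$ for $\omega_1,\dots,\omega_{16N}$, the first being the
outermost. Let $\tilde M_i$ be the map of Step 2 for the $i$th ring, and let $J_i$
be the affine reflection with $\tilde M_i=J_iM$ inside it. Use
$J_1\cdots J_{i-1}\tilde M_i$ on the $i$th ring, $J_1\cdots J_iM$ in the region
immediately inside it, and $M$ outside the first ring.

This defines a smooth map on $\R^2$ which pulls back $Q$ to zero outside $B_r$.
On $B_r$ it is a translate of $S_tM$. The linear part of $J_1\cdots J_i$ is a
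power of $S_\tau$ times a map close to $Id$ or $J_{\omega_0}$. By \eqref{jac} the
$x$-component of our map has positive Jacobian everywhere. It is the identity
outside a compact set, so it is a diffeomorphism of $\R^2$. Hence the image is a
smooth graph $M_t$.
\end{proof}

\section{Tubes, charts and two perturbations}
We next describe the neighborhoods of the faces. In the frame $F_\sigma$ let
$d_\sigma$ be the distance to $\sigma$. Let $\cL_\sigma$ be the set of affine
functions $\ell(x'')$ with $|\nabla\ell|=1$ which are nonnegative on $\sigma$ and
vanish on one of its facets, and let
$\Phi_\sigma=-\sum_{\ell\in\cL_\sigma}\ln\ell$. For a large constant $\Lambda$
and small $s>0$ define
\[
T_\sigma(s)=\{|x'|\leq s,\ \ell\geq\Lambda s\text{ for all }\ell\in\cL_\sigma\},
\qquad
\Sigma(s)=\bigcup_{{\rm codim}\,\sigma\geq3}\{d_\sigma\leq s\}.
\]
The \emph{ends} of the tube $T_\sigma(s)$ are its points with
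$\ell\leq2\Lambda s$ for some $\ell$. Its \emph{core} consists of the other points
with $|x'|\leq c_0s$.

The distance to a nonempty intersection of two polyhedra is bounded by a constant
times the sum of the distances to them \cite{Hoffman}. Hence for $\Lambda$ large,
$T_\sigma(s)$ has distance at least $c\Lambda s$ from the faces that do not
contain $\sigma$. In particular $Z=Z_\sigma$ on it, and the tubes of distinct
faces of equal dimension are disjoint. For the same reason, a point with
$d_\sigma\leq s$ and $\ell\leq2\Lambda s$ for some $\ell$ is within $Cs$ of a
facet of $\sigma$. Given $j_0$ and $C_0$, we can therefore choose constants
$1\ll r_{j_0}\ll\dots\ll r_n$ such that the following holds for small $\rho$.
\begin{enumerate}
\item[(T)] The cores of the tubes $T_\sigma(r_j\rho)$ with
$j={\rm codim}\,\sigma\geq j_0$ cover the $C_0\rho$-neighborhoods of these faces.
The ends of each of these tubes are covered by cores of higher codimension.
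\end{enumerate}
Indeed, a point $x$ lies in the core of a face of maximal codimension $j$ with
$d_\sigma(x)\leq c_0r_j\rho$.

We use two kinds of small frames. The \emph{product chart} of $T_\sigma(s)$ at $x$
is obtained from $F_\sigma$ by moving the origin to $(0,x'')$ and composing with
$\Delta_{A,s}$, where
\[
A={\rm diag}\big(s\,Id,\ \nabla^2\Phi_\sigma(x'')^{-1/2}\big).
\]
In it $Z$ is still $Z_\sigma$, and all derivatives of $\Phi_\sigma$ and of the
functions $\ell/\ell(x'')$ are bounded at $x$. To define the $\rho$-\emph{chart}
at $x\in U$, fix a cell $\sigma_0\ni x$. In the frame $F_{\sigma_0}$ move the
origin to $x$ and compose with $\Delta_{A,\rho}$, where
\[
A=\rho\,G_\rho^{-1/2},\qquad
G_\rho=\sum_{\ell\in\cL_{\sigma_0}}\frac{\rho^2\,\d\ell^2}{(\rho+\ell(x))^2}\leq C\,Id .
\]
A deficit which is $Id$ in the $\rho$-chart is $G_\rho$ in $F_{\sigma_0}$. A bound
``in charts'' means a bound at each point in the chart at that point.

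\begin{lemma}\label{lem:charts}
Let $\rho$ be small.
\begin{enumerate}
\item[(i)] For $r\geq1$ and $x\in T_\sigma(r\rho)$, the $\rho$-chart and the
product chart at $x$ are equivalent, with a constant that depends on $r$.
\item[(ii)] In each $\rho$-chart, $Z$ is $C$-Lipschitz on the ball $B_c$, and the
$\rho$-charts at the points of this ball are equivalent. There is a smooth cut-off
function which equals $1$ near $\Sigma(\rho)$, is supported in $\Sigma(C_*\rho)$
for a constant $C_*$, and has bounded derivatives of each order in $\rho$-charts.
\item[(iii)] Let $\rho=\Theta\e$ with $\Theta\geq1$. Bounds for the derivatives of
a function in $\rho$-charts also hold in $\e$-charts. If a graph $Y_1$ satisfies
$|Y_1-Z|+|\nabla Y_1|\leq L$ in $\e$-charts, then $|Y_1-Z|\leq L/\Theta$ and
$|\nabla Y_1|\leq CL$ in $\rho$-charts.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i) the cell $\sigma_0$ contains $\sigma$. Those $\ell\in\cL_{\sigma_0}$ which
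vanish on $\sigma$ satisfy $0\leq\ell(x)\leq Cr\rho$, and they span the linear
functions of $x'$. The restrictions of the others to $\{x'=0\}$ define $\sigma$.
So they include positive multiples of all members of $\cL_\sigma$, and each of
them is a nonnegative combination of these members and the constant $1$. For them
$\rho+\ell(x)$ is comparable to $\ell(0,x'')$, because $\Lambda$ is large. Hence
$G_\rho$ is comparable to $|\d x'|^2+\rho^2\nabla^2\Phi_\sigma$. This bounds the
part $\Delta_{A,a}$ of the change of frame. The remaining part is determined by
the affine piece of $Z_\sigma$ on $\sigma_0$, which is bounded.

By (T) with $j_0=0$ every point lies in a core. A small ball around it in the
product chart stays in the tube, and each $\ell\in\cL_\sigma$ changes on this ball
by at most a factor $2$. With (i) this gives the first statement of (ii). As in
Lemma \ref{lem:cover} we obtain coverings by small balls with bounded overlap, and
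partitions of unity with bounded derivatives. By (T) with $j_0=3$, the balls that
meet $\Sigma(2\rho)$ lie in $\Sigma(C_*\rho)$. This gives the cut-off function.

Finally, $G_\e\leq G_\rho\leq\Theta^2G_\e$. So one passes from the $\e$-chart to
the $\rho$-chart by a map $\Delta_{A,1/\Theta}$ with $|A|\leq1$ and
$|A^{-1}|\leq\Theta$, which gives (iii).
\end{proof}

A field $D\geq0$ of quadratic forms with smallest eigenvalue $\lambda$ will be
called $K$-\emph{tame} if
\[
|D|+|\nabla D|+|\nabla^2D|\leq K\lambda^{5/6}.
\]
At each point it is then either zero or positive definite. Up to a change of $K$,
tameness is preserved by finite sums and by passing to equivalent frames.

Our first perturbation creates a positive deficit in the core of a tube. Let
$\chi(s)=e^{-1/s}$ for $s>0$ and $\chi(s)=0$ for $s\leq0$. Fix $\kappa_0>0$ with
$9\kappa_0\,\#\cL_\sigma\leq1$ for all $\sigma$.

\begin{lemma}\label{lem:slack}
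Let ${\rm codim}\,\sigma\geq2$, and let $Y_1=(x,v,u)$ be a graph over
$T_\sigma(s)$ with $|v-v_\sigma|\leq b/4$ in product charts. In these charts put,
for $0<\kappa\leq1$,
\[
\psi=b(1+|x'|^2)-\nu_\sigma\cdot v,\qquad
X=\kappa\chi(\psi)\big(0,\ \nu_\sigma,\ (2bx',\kappa_0\psi^2\nabla\Phi_\sigma)\big).
\]
Then $X=0$ for $|x'|\geq1/2$. The form $\Gamma=D_{Y_1+X}-D_{Y_1}$ is nonnegative,
and $\Gamma\geq c\kappa\,Id$ for $|x'|\leq c_0$. Where $v$ is bounded in $C^3$,
$\Gamma$ is tame with a constant that depends on this bound.
\end{lemma}
\begin{proof}
The field $X$ does not depend on the choice of the product chart, since $u''$
transforms like a gradient. We have $\psi\leq1$ everywhere, $\psi\leq-b$ for
$|x'|\geq1/2$ by \eqref{pointed}, and $\psi\geq b/2$ for $|x'|\leq c_0$. From the
definition of the deficit,
\[
\frac\Gamma\kappa=\chi'(2-\kappa\chi')\,\d\psi^2+4b\chi|\d x'|^2
+2\kappa_0\psi^2\chi\nabla^2\Phi_\sigma+2\kappa_0(1+2\psi)\chi\,\d\psi\,\d\Phi_\sigma .
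\]
Here $\chi'=\chi/\psi^2\leq1$ and
$\d\Phi_\sigma^2\leq\#\cL_\sigma\,\nabla^2\Phi_\sigma$. By Young's inequality the
last term is at least
$-\chi'\d\psi^2-\kappa_0\psi^2\chi\nabla^2\Phi_\sigma$. Hence
$\Gamma\geq c\kappa\psi^2\chi(\psi)Id$. If $v$ is bounded in $C^3$, then $\Gamma$
and its first two derivatives are bounded by a multiple of
$\kappa\psi^{-C}\chi(\psi)$. This implies tameness.
\end{proof}

The second perturbation will bound the cost density near the boundary of the
isometric region.

\begin{lemma}\label{lem:zeta}
Let $(x,v,u)$ be a smooth graph over $B_r$ with $\|v\|_{C^3}\leq K$ and $K$-tame
deficit. Then there is $\zeta\in C_c^2(B_r,\R^k)$ such that
\begin{align}
|\nabla^l\zeta|&\leq C\lambda^{(5-l)/6}\qquad\text{for }l=0,1,2,\label{zeta1}\\
\zeta\cdot\partial_\xi^2v&\geq c\,\lambda^{5/6}|\partial_\xi^2v|\,{\bf 1}_{B_{r/2}}
-C\lambda|\xi|^2,\label{zeta2}
\end{align}
where the constants also depend on $K$ and $r$.
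\end{lemma}
\begin{proof}
Differentiating the deficit twice gives the Gauss equation
\[
\partial_\xi^2D(\eta)+\partial_\eta^2D(\xi)-2\partial_\xi\partial_\eta D(\xi,\eta)
=2\,\partial_\xi^2v\cdot\partial_\eta^2v-2|\partial_\xi\partial_\eta v|^2 .
\]
Thus $\partial_\xi^2v\cdot\partial_\eta^2v\geq-C\lambda^{5/6}$ for unit vectors
$\xi,\eta$. At a point where $\lambda>0$, normalize those vectors
$\partial_\xi^2v$, $|\xi|=1$, whose length is at least a large multiple of
$\lambda^{5/12}$. The resulting unit vectors have mutual products at least
$-1/(2k+2)$. By Carath\'eodory's theorem every point of their convex hull has
squared norm at least $1/(2k+2)$. Let $\phi$ be the point of least norm, or
$\phi=0$ if there are no such vectors. Then
\begin{equation}\label{phi}
\phi\cdot\partial_\xi^2v\geq c|\partial_\xi^2v|-C\lambda^{1/6}|\xi|^2 .
\end{equation}
The function $\lambda^{1/6}$ is Lipschitz by tameness. So $\{\lambda>0\}$ has a
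covering with bounded overlap by balls with centers $x_i$ and radii
$c\lambda(x_i)^{1/6}$, on which $\lambda$ is comparable to $\lambda(x_i)$. Let
$\theta_i$ be a corresponding partition of unity. As $\nabla^2v$ is Lipschitz,
\eqref{phi} holds on the $i$th ball with $\phi=\phi(x_i)$. We take for $\zeta$ the
product of $\sum_i\theta_i\lambda(x_i)^{5/6}\phi(x_i)$ and a cut-off function that
equals $1$ on $B_{r/2}$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}
\begin{proof}[Proof of Proposition \ref{prop}]
The construction has two small parameters, $t$ from Lemma \ref{lem:rings} and
$\e\ll t$. No constant depends on $\e$, and dependence on $t$ is always indicated.

{\bf 1.} \emph{Faces of codimension one and two.} For each fold $\sigma$ we
replace $Z$ over $T_\sigma(\e)$ by the graph of Lemma \ref{lem:fold}, dilated by
$\e$ and extended trivially in $x''$.

Let $\sigma$ have codimension two. A mollification of $Z_\sigma$ at scale $1$ is
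Lipschitz, has bounded distance from $Z_\sigma$, and has $D\geq0$ by concavity.
Join it to the rounded cone with a cut-off function in the annulus
$c_0r/2\leq|x'|\leq c_0r$. This gives a smooth graph $M$ over $\R^2$ with
$D\geq-(C/r)Id$ for $|x'|\leq c_0r$ and $D=0$ elsewhere. Dilate $M$ by $\e$, and
apply Lemma \ref{lem:slack} with $\kappa=1$ over $T_\sigma(r\e)$. If $r$ is a
large constant, the result $M^+$ has $C$-tame deficit and bounded derivatives in
product charts. It agrees with $M$ and is isometric for $|x'|\geq r\e/2$.

Let $M_t$ be given by Lemma \ref{lem:rings}, with $M_t=M$ for $|x'|\geq r_t$,
where $r_t\geq r/t$. Over $T_\sigma(2r_t\e)$ we use $M_t$, dilated by $\e$. Its
central part is the image of $M$ under a frame which acts as a translate of $S_t$
in the cross-section and fixes $x''$ and $u''$. We replace this part by the image
of $M^+$. The images of the product charts of $T_\sigma(r\e)$ under this frame
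will be called \emph{inner charts}.

Outside $\Sigma(C(t)\e)$ these pieces form a smooth graph $Y_1$ with $D\geq0$. By
Lemma \ref{lem:charts}(i), in $\e$-charts $Y_1-Z$ and the derivatives of $Y_1$ of
each order are bounded by $C(t)$, and $D$ is $C(t)$-tame. The deficit vanishes
except on the central parts, for which we have estimates that are uniform in $t$:
\begin{enumerate}
\item[(I)] In inner charts $Y_1$ is bounded by $C$ in $C^3$, and $D$ is $C$-tame.
Relative to $F_\sigma$ an inner chart has amplitude $r\e$, and its unit form is
$t^2|\d x'|^2+r^2\e^2\nabla^2\Phi_\sigma\leq Ct^2Id$. The central part has volume
at most $C\e^2/t^2$ in $F_\sigma$.
\end{enumerate}

{\bf 2.} \emph{Faces of higher codimension.} Let $\rho=\Theta\e$ with
$\Theta=\Theta(t)$ large, and write $\Sigma_l=\Sigma(C_*^l\rho)$. With the cut-off
function $\vartheta$ of Lemma \ref{lem:charts}(ii), the graph
$\vartheta Z+(1-\vartheta)Y_1$ is defined over all of $U$. In $\rho$-charts it is
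$C(t)$-Lipschitz and within $C(t)/\Theta$ of $Z$, with $C(t)$ independent of
$\Theta$. By concavity its deficit is at least $-(C(t)/\Theta)Id$ on $\Sigma_1$.

Take the tubes of (T) with $j_0=3$ and $C_0=C_*^3$. For $j=3,\dots,n$ in turn, and
for each face of codimension $j$, add to the current graph the field $X$ of Lemma
\ref{lem:slack} with $\kappa=\kappa_j$, multiplied by
\[
\prod_{\ell\in\cL_\sigma}\vartheta_0\big(\ell/(\Lambda r_j\rho)\big).
\]
Here $\vartheta_0$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on
$[2,\infty)$. The hypothesis of the lemma holds if $\Theta$ is large and all
$\kappa_j$ are small.

Stage $j$ changes the deficit by at most $C(t)\kappa_j$ in $\rho$-charts. It can
lower the deficit only on the ends of its tubes, and these lie in cores of higher
codimension. Consider a point that lies in a core, and let $j$ be the largest
codimension of such a core. At this point the final deficit is at least
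\[
\Big(c\kappa_j-C(t)\sum_{i<j}\kappa_i-C(t)/\Theta\Big)Id .
\]
We choose $1\gg\kappa_n\gg\dots\gg\kappa_3\gg1/\Theta$, depending on $t$, and call
the resulting graph $Y_2$. Then $D\geq c(t)Id$ on all cores, and in particular on
$\Sigma_3$. Outside the cores $D$ is the sum of $D_{Y_1}$ and at most $n$ of the
forms $\Gamma$, so it is $C(t)$-tame in $\e$-charts. Outside $\Sigma_1$ the graph
$Y_2$ is smooth, with bounds $C(t)$ in $\e$-charts. By (I) we also have
$D\leq Ct^2Id$ there in the frames $F_i$, if $\kappa_n$ is small enough.

{\bf 3.} \emph{Smoothing and reduction of the deficit on $\Sigma_3$.} We work in
$\e$-charts. Write a cut-off function which is $1$ near $\Sigma_1$ and supported
in $\Sigma_2$ as a sum $\sum\theta_i$ of nonnegative functions supported in small
balls. Replace $Y_2$ by $Y_2+\sum\theta_i(Y_{2,i}-Y_2)$, where $Y_{2,i}$ is a
mollification of $Y_2$ in the $i$th chart. If the radius of mollification is a
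small number depending on $t$, then by concavity we still have $D\geq c(t)Id$ on
$\Sigma_3$. The graph is now smooth, with bounds $C(t)$ for the derivatives of
each order.

Next we perform one stage of Nash's construction. Let $\vartheta$ be a cut-off
function which is $1$ on $\Sigma_2$ and supported in $\Sigma_3$. Let
$\sum\theta_i^2=1$ on its support, where the $\theta_i$ are supported in very
small balls with centers $x_i\in\Sigma_3$ and bounded overlap. Write
$D_{x_i}=\sum_{l=1}^n\d\phi_{il}^2$ with linear functions $\phi_{il}$. For small
$\tau>0$ apply \eqref{normal} with
\[
\zeta=\sqrt{1-\tau}\;\frac{\vartheta\theta_i}{\mu}\,
(\cos\mu\phi_{il},\ \sin\mu\phi_{il},\ 0,\dots,0).
\]
This lowers the deficit by $(1-\tau)\vartheta^2\theta_i^2\,\d\phi_{il}^2$, up to
an error $O(1/\mu)$. We split the pairs $(i,l)$ into a bounded number of classes
with disjoint supports, and treat the classes in turn with rapidly increasing
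$\mu$. The new deficit is $(1-(1-\tau)\vartheta^2)D$, up to an arbitrarily small
error supported in $\Sigma_3$.

Choosing $\tau$ and the other parameters in terms of $t$, we obtain a smooth graph
$Y_3$ over $U$ with the following properties. In $\e$-charts it is bounded by
$C(t)$ in $C^3$ and has $C(t)$-tame deficit. In the frames $F_i$ it satisfies
$D\leq Ct^2Id$. Outside $\Sigma(C(t)\e)$ it equals $Y_1$, so that (I) applies.

{\bf 4.} \emph{The amplitude.} In this step $v$ and $D$ refer to $Y_3$. Let
$U'=\{D>0\}$. We cover $U'$ by the concentric halves of two families of balls,
each with bounded overlap. The first family consists of balls of radius $c$ in
inner charts on which (I) holds. It covers the part of $U'$ outside a set
$\Sigma(C(t)\e)$. The second family consists of balls in $\e$-charts. It covers the
rest and is contained in a larger set of the same form.

Let $\zeta_1$ and $\zeta_2$ be the sums of the fields of Lemma \ref{lem:zeta} over
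the two families. Define $Y'=(x,v',u')$ from $Y_3$ by \eqref{normal} with
$\zeta=\alpha_1\zeta_1+\alpha_2\zeta_2$. By \eqref{zeta1} and \eqref{zeta2}, the
negative contributions to
$2\alpha_j\zeta_j\cdot\partial_\xi^2v-2\alpha_j^2|\partial_\xi\zeta_j|^2$ are at
most $D(\xi)/4$ if $\alpha_1=c$ and $\alpha_2=c(t)$ are small. Hence $Y'$ is $C^2$,
its deficit $D'$ vanishes outside $U'$, and on $U'$
\begin{equation}\label{prepared}
\begin{gathered}
D'(\xi)\geq\tfrac12\lambda|\xi|^2+c\lambda^{5/6}|\partial_\xi^2v|,\\
|D'|\leq C\lambda^{5/6},\qquad|\nabla D'|\leq C\lambda^{2/3},\qquad
|\nabla^2\zeta|\leq C\lambda^{1/2}.
\end{gathered}
\end{equation}
Outside a set $\Sigma_*=\Sigma(C(t)\e)$ these estimates hold in inner charts, with
constants independent of $t$. Everywhere they hold in $\e$-charts, with constants
that depend on $t$. For $\alpha_2$ small we still have $D'\leq Ct^2Id$ in the
frames $F_i$.

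In either chart let $x\in U'$ and $a=\beta\lambda(x)^{5/6}$, with $\beta$ small in
terms of the constants in \eqref{prepared} and the tameness constant. The
ellipsoid $E(x,a)$ of $Y'$ has radius at most $C\beta\lambda(x)^{1/3}$, so
$\lambda$ is comparable to $\lambda(x)$ on it. It is contained in $U'$, and in
$K_i(4)$ if $x\in K_i(1)$. In the original coordinates it therefore lies in
$B_1(x)$. On this ellipsoid \eqref{prepared} gives
\begin{align*}
a|\partial_\xi D'(\eta)|&\leq C\beta\lambda^{3/2}|\xi||\eta|^2
\leq\tfrac12D'_x(\xi)^{1/2}D'_x(\eta),\\
a|\partial_\xi^2v'|&\leq C\beta\big(\lambda^{5/6}|\partial_\xi^2v|
+\lambda^{4/3}|\xi|^2\big)\leq\tfrac12D'(\xi)\leq D_x'(\xi).
\end{align*}
So $a$ is admissible in \eqref{gauge}, and $|D'|/a$ is bounded in the chart. We
enlarge $\Sigma_*$ by a factor depending on $t$ and return to the frames $F_i$. By
(I), the quotient $|D'|/a$ is at most $Ct^2/\e$ outside $\Sigma_*$. On $\Sigma_*$
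it is at most $C(t)/\e$.

{\bf 5.} \emph{Choice of the parameters.} Now $a$, $D$ and $m$ refer to $Y$ again.
By Lemma \ref{lem:cover}(b), the two bounds of Step 4 hold for $m'/m$ in the
original coordinates, up to a constant. On $K_i(1)$ the functions $m$ and
$e^{-|x-x_0|}$ vary by bounded factors. The sets $U'\setminus\Sigma_*$ and
$\Sigma_*$ occupy fractions at most $C\e^2/t^2$ and $C(t)\e^3$ of $K_i(1)$. Summing
over $i$ we get, for $2\leq p\leq3$,
\[
\int_{U'}(m')^pe^{-|x-x_0|}\,\d x\leq
\big(Ct^{2p-2}\e^{2-p}+C(t)\e^{3-p}\big)\int_Um^pe^{-|x-x_0|}\,\d x .
\]
We fix first $t$ and then $\e$ such that the bracket is at most $1/4$ for $p=2$. It
is then at most $1/2$ for some $p>2$, which proves (iii). Since $D'\leq Ct^2D$, (i)
holds for $t$ small.

Now $t$ and $\e$ only depend on $n$ and $k$. So $Y'-Y$ is bounded by $C$ in $C^2$
in the frames $F_i$, and hence near the origin in the frames $F_x$ from the proof
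of Lemma \ref{lem:cover}. For $F_x$ we have $|A^{-1}|=|D_x|^{1/2}/a(x)$ and
$P=\nabla v(x)$. Undoing this frame gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Here constants may also depend on $L$. By scaling it is enough to find an isometric
immersion with $|y-f|\leq C$ and $\int_{B_1(x_0)}|\nabla^2y|^p\leq C$ for all $x_0$.
After mollification we may assume that $f$ is smooth and $|\nabla^2f|\leq C$. Let
$\bar f$ denote the first $n$ components of $f$. Since $s\mapsto(s+\bar f(s))/2$ is
a bi-Lipschitz diffeomorphism, the set $\{z:\pi_-z=f(\pi_+z)\}$ is a graph $Y_0$
over $U_0=\R^n$. Its first and second derivatives are bounded, and
$D_0\geq(1-L^2)Id$. Thus $m_0\leq C$.

Given $Y_j$ and $U_j$, let $Y_{j+1}$ and $U_{j+1}$ be provided by Proposition
\ref{prop}, with $Y_{j+1}=Y_j$ outside $U_j$. Put $w_j=Y_{j+1}-Y_j$. On $U_j$ we
have $|D_j|\leq C4^{-j}$ and, by the definition of the amplitude,
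\[
a_j\leq|D_j|^{1/2}\min\{1,{\rm dist}(\cdot,\partial U_j)\}.
\]
Property (ii) with $l=1$ shows that $\nabla v_j$ is bounded uniformly in $j$.
Therefore
\[
|w_j|\leq Ca_j,\qquad|\nabla w_j|\leq C|D_j|^{1/2},\qquad|\nabla^2w_j|\leq Cm_j
\qquad\text{on }U_j .
\]
Suppose that $Y_j\in C^1(\R^n)$ and $D_j=0$ outside $U_j$. Then $D_j$ tends to zero
at $\partial U_j$. So $w_j\in C^1(\R^n)$ with $\nabla w_j=0$ outside $U_j$, and the
supposition carries over to $j+1$. The continuous function $\nabla w_j$ vanishes
outside $U_j$ and is $C^1$ in $U_j$. By (iii),
\[
\int_{U_j}|\nabla^2w_j|^pe^{-|x-x_0|}\,\d x\leq C2^{-j}.
\]
Hence $\nabla w_j$ is absolutely continuous on almost every line, and
$w_j\in W^{2,p}_{\rm loc}(\R^n)$.

It follows that $Y_j$ converges in $C^1$ and in $W^{2,p}_{\rm loc}$ to an isometric
graph $Y=(x,v,u)$ with
\[
|Y-Y_0|+|\nabla Y|\leq C,\qquad\int_{B_1(x_0)}|\nabla^2Y|^p\,\d x\leq C .
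\]
The map $s=\pi_+Y=x+u/2$ satisfies ${\rm sym}\nabla s\geq Id$, because
$2\,{\rm sym}\nabla u=\nabla v^T\nabla v$. So it is a bi-Lipschitz $C^1$
diffeomorphism of $\R^n$. Let $y=(\pi_-Y)\circ s^{-1}$. The equation $D=0$ says that
$y$ is an isometric immersion. The bound for $Y-Y_0$ gives $|y-f|\leq C$, and the
chain rule gives the bound for $\nabla^2y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:energy}]
The upper bound is Theorem \ref{mainthm} with $f=0$ and $r=R$. For $y\in V_R$ the
interpolation inequality
$\|\nabla y\|_{L^2}^2\leq C\|y\|_{L^2}(\|y\|_{L^2}+\|\nabla^2y\|_{L^2})$ gives
\[
n|B_1|-CE_h(y)^{1/2}\leq\int_{B_1}|\nabla y|^2\,\d x
\leq CR^2+C\frac RhE_h(y)^{1/2},
\]
which implies the lower bound. For fixed $R$, minimizers $y_h$ are bounded in
$W^{2,2}$. A weak limit $y$ is an isometric immersion in $V_R$, so
\[
\|\nabla^2y_h\|_{L^2}^2\leq h^{-2}E_h(y_h)\leq h^{-2}E_h(y)=\|\nabla^2y\|_{L^2}^2 .
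\]
Together with weak lower semicontinuity this gives strong convergence and the
remaining statements.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
For $f=0$ the graph $Y_0=(x,0,2x)$ is invariant under the translations by
$(Nj,0,2Nj)$, $j\in\Z^n$. Throughout the iteration $|D|\leq4$ and $a\leq2$, so the
diagonal entries of the frames $F_x$ are bounded above. If $N$ is a large power of
$2$, these translations therefore map each frame $dg$ in the proof of Lemma
\ref{lem:cover} to a frame of the same form. So the frames, the colors and all
coverings and partitions of unity can be chosen periodically. Then every $Y_j$ is
invariant and $y$ has the periods $2N\Z^n$. It remains to rescale.
\end{proof}

{\bf Remark.} The proof does not give an explicit value of $p$, and we have not
determined the optimal one. For $k<n$ the results and examples of \cite{JP} suggest
that the threshold is $p=k+1$. In our construction the faces of codimension at least
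three would allow every $p<3$. The further restriction comes from the conical
singularities, which Lemma \ref{lem:rings} flattens but does not remove.

\end{document}
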